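# Failure of the L¹ Ergodic Theorem for Simple Random Walks on Solvable Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Averages along a symmetric random walk on a group converge almost everywhere, at even times, for every function in $L\log L$. For finitely supported walks on groups of polynomial growth, integrability is enough. We show that this does not extend to amenable groups. On the solvable group $\mathbb Z\wr(\mathbb Z\wr\mathbb Z)$, every finitely supported symmetric generating walk fails the pointwise ergodic theorem in $L^1$, in every free action. The failure persists for every integrability condition of order $o(u\log\log u)$. The same holds for free solvable groups of rank at least two and derived length at least three. We also obtain counterexamples for all such walks on free groups and hyperbolic surface groups, and a lower bound of order $\log d$ for the weak type $(1,1)$ constant on $\mathbb Z\wr\mathbb Z^d$.

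**Keywords:** amenable groups; convolution powers; maximal inequalities; pointwise ergodic theorems; wreath products

## 1. Introduction

A random walk gives a way of averaging a function over the orbits of a group action. When the walk is symmetric, the averages are the powers of a self-adjoint Markov operator. Their even subsequence converges almost everywhere for functions in $L^p$ with $p>1$, and also in $L\log L$ (Stein, 1961; Rota, 1962; Oseledets, 1965).

The endpoint $L^1$ behaves differently. Ornstein (1968) found a self-adjoint Markov operator for which convergence fails there. Tao (2015) adapted this construction to spherical averages on free groups, and Bowen and Burton (2020) adapted it to $\mathrm{PSL}_2(\mathbb R)$. These groups are not amenable.

For amenable groups the known results point the other way. Averages over tempered Følner sets converge for all integrable functions (Lindenstrauss, 2001). So do the averages along strictly aperiodic, centered walks of finite variance on $\mathbb Z$ (Bellow and Calderón, 1999). On groups of polynomial growth, the Gaussian bounds of Hebisch and Saloff-Coste (1993) dominate a finitely supported symmetric walk by ball averages, which again gives the $L^1$ theorem.

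This leaves the question of whether simple random walk on every finitely generated amenable group satisfies the $L^1$ theorem. We answer it negatively, for familiar solvable groups and for all their finite generating sets. We know of no earlier counterexample with a finitely supported symmetric walk on an amenable group.

### 1.1 A Guiding Example and Summary of Results

Consider heat flow on a circle, and suppose that we may add mass at times of our choosing. For each $\omega\in\{0,1\}^k$, add mass $2^{-k}$ near the point $\sum_j\omega_j2^{-j}$ at time $\sum_j\omega_j4^{-j}$. The total mass is one.

Now look at the place and time attached to $\omega$. For each $j$ with $\omega_j=1$, mass $2^{-j}$ was added about $4^{-j}$ time units earlier, at distance about $2^{-j}$. This mass contributes a constant to the present density. Most points therefore see a density of order $k$ at some time.

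In an ergodic theorem all mass is present from the start, so it must be stored and released later. The use of such delays goes back to Ornstein (1968) and Tao (2015). Tao's delays use the geometry of a tree. Ours use Brownian motion on a torus of high dimension, which leaves a small set and becomes uniform at a sharply determined time. Motion on the circle is switched off until then. Both motions consist of translations, one of them controlled by the other, so they can be generated by a wreath product of abelian groups.

Section 3 states the results. Section 4 constructs the diffusion, and Section 5 shows that every walk under consideration can imitate it. Section 6 completes the proofs. The estimate for the torus is proved in the Appendix.

## 2. Notation and Preliminaries

### 2.1 Random Walk Averages

Call a probability measure $\mu$ on a group $G$ *admissible* if it is symmetric and its support is finite and generates $G$. An *action* is a measure preserving action on a standard probability space $(\Omega,\nu)$. It is *free* if almost every point has trivial stabilizer. We write
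$$Pf(x)=\sum_g\mu(g)f(gx),\qquad P^nf(x)=\sum_g\mu^{*n}(g)f(gx).$$
The operator $P$ is positive, self-adjoint on $L^2$, and a contraction on $L^1$ and $L^\infty$.

We use the following form of the Rokhlin lemma of Ornstein and Weiss (1987).

**Tower lemma.** *Let a countable amenable group $G$ act freely, let $K\subset G$ be finite, and let $\eta>0$. There are finite sets $F_1,\dots,F_l\subset G$ and measurable sets $B_1,\dots,B_l$ with the following properties. The sets $gB_i$, for $g\in F_i$ and $i\le l$, are disjoint and have total measure at least $1-\eta$. For each $i$, at least a fraction $1-\eta$ of the elements $g\in F_i$ satisfy $Kg\subset F_i$.*

### 2.2 The Groups Considered

Let $W_d=\mathbb Z\wr\mathbb Z^d$. It has generators $a_1,\dots,a_d,b$. The defining relations say that the $a_r$ commute, and that the conjugates of $b$ by elements of $\langle a_1,\dots,a_d\rangle$ commute. Our hypothesis on a finitely generated group $G$ is the following.

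> **(W)** For every $d$, some subgroup of finite index in $G$ maps onto $W_d$.

**Lemma 1.** *Condition (W) holds for:*

1. *the group $\mathbb Z\wr(\mathbb Z\wr\mathbb Z)$;*
2. *free solvable groups of finite rank at least two and derived length at least three;*
3. *finitely generated groups with a finite index subgroup that maps onto a nonabelian free group.*

*Proof.* (1) Summing lamps over residue classes maps $\mathbb Z\wr\mathbb Z$ onto $\Lambda=\mathbb Z^d\rtimes\mathbb Z/d\mathbb Z$. Summing lamps over the fibers of this map sends $\mathbb Z\wr(\mathbb Z\wr\mathbb Z)$ onto $\mathbb Z\wr\Lambda$. The subgroup $(\bigoplus_\Lambda\mathbb Z)\rtimes\mathbb Z^d$ has finite index. Forgetting the lamps outside $\mathbb Z^d\subset\Lambda$ maps it onto $W_d$.

(2) It suffices to treat $F/F'''$, with $F$ free. The kernel $N$ of a surjection $F\to\mathbb Z/d\mathbb Z$ is free of rank at least $d+1$. Since $W_d$ is metabelian, $N/N''$ maps onto it. Moreover $F'\subset N$, so $F'''\subset N''$.

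(3) A nonabelian free group has finite index subgroups of arbitrarily large rank. ∎

The groups in (1) and (2) are solvable, hence amenable. Part (3) covers nonabelian free groups and orientable surface groups of genus at least two.

## 3. The Main Results

**Theorem 2.** *Let $G$ satisfy (W), and let $\mu$ be admissible. Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(u)=o(u\log\log u)$ as $u\to\infty$. There are an ergodic action of $G$ and an integrable $f\ge0$ such that*
$$\int\Phi(f)\,d\nu<\infty,\qquad \limsup_{n\to\infty}P^{2n}f=\infty\quad\text{almost everywhere}.$$
*If $G$ is amenable, such a function exists in every free action of $G$.*

Theorem 2 follows from a quantitative statement that needs only one wreath product.

**Theorem 3.** *There are absolute constants $c,C>0$ with the following property. Let $k\ge1$, $m=32^k$ and $M_k=2(10\sqrt m)^m$. Suppose that a finite index subgroup of $G$ maps onto $W_{m+1}$, and let $\mu$ be admissible. Then there are an action of $G$, an integer $n_0$, and a function $0\le f\le M_k$ of integral one such that*
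$$\nu\Big\{\max_{n\le n_0}P^{2n}f\ge ck\Big\}\ge1-\frac Ck.\tag{1}$$

The constants do not depend on the walk or on the index of the subgroup.

Theorem 3 also applies to the metabelian groups $W_d$, since $W_d$ maps onto $W_{m+1}$ when $d\ge m+1$. Let $K(\mu)$ be the least constant such that
$$\nu\Big\{\sup_n|P^nf|>s\Big\}\le K(\mu)\,\frac{\|f\|_1}{s}$$
for all $s>0$, in all actions. Taking $k=\lfloor\log_{32}(d-1)\rfloor$ for large $d$ shows that every admissible measure on $W_d$ satisfies
$$K(\mu)\ge c'\log d,$$
with $c'>0$ absolute. For comparison, the weak type constant of the heat semigroup on $\mathbb R^d$ is $O(\log d)$ by Spector and Stockdale (2026), and $O(\log\log d)$ by Wang et al. (2026).

## 4. A Diffusion With a Large Maximal Function

### 4.1 A Clock on a Torus

Let $R=10\sqrt m$, let $\mathcal Y=(\mathbb R/R\mathbb Z)^m$, and let $\lambda$ be the uniform probability measure on $\mathcal Y$. Densities on $\mathcal Y$ are taken with respect to $\lambda$.

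**Lemma 4.** *There is an absolute constant $C_0$ such that the following holds for $m\ge1$, $0<\delta\le1/2$ and $\eta=C_0/(m\delta^2)$. There is a smooth function $\gamma:\mathcal Y\to[0,1]$ with*
$$\lambda\{\gamma\ne1\}\le\eta,$$
*and for each $\tau\in[0,1]$ there is a smooth probability density $h_\tau\le R^m$, such that Brownian motion $Y$ started from $h_\tau$ has two properties:*

*(a) With probability at least $1-\eta$, we have $\gamma(Y_s)=0$ for all $s\le\tau$.*

*(b) For $t\ge\tau+\delta$, the density $q_t$ of $Y_t$ satisfies $\int(1-q_t)_+\,d\lambda\le\eta$.*

The function $\gamma$ is the switch of Section 1.1. It is the same for all $\tau$, so the release time is set by the initial density alone. The proof is in the Appendix.

### 4.2 Releasing the Mass

Let $\Xi=\mathcal Y\times\mathbb R/\mathbb Z$, with its uniform probability measure, and put
$$L=\tfrac12\Delta_y+\tfrac12\gamma(y)^2\partial_z^2.\tag{2}$$
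Its semigroup is
$$T_tf(y,z)=\mathbb E\,f\Big(y+B_t,\ z+\int_0^t\gamma(y+B_s)\,d\beta_s\Big),$$
where $B$ and $\beta$ are independent standard Brownian motions.

The coefficients are smooth and periodic. Hence, for smooth $f$, the function $T_tf$ is smooth, its derivatives are bounded on bounded time intervals, and $\partial_tT_tf=LT_tf$. Since $L$ is symmetric, differentiating $\langle T_sf,T_{t-s}g\rangle$ in $s$ shows that $T_t$ is symmetric. Thus $T_tf$ is also the density at time $t$ of the diffusion $(Y,Z)$ started from the density $f$.

**Proposition 5.** *Let $m=32^k$ and $\delta=4^{-k}/3$, and take $\gamma$ from Lemma 4. There are a smooth probability density $f\le M_k$ on $\Xi$ and a finite set $\mathcal T\subset[0,1]$ such that*
$$\max_{t\in\mathcal T}T_tf\ge \frac{c_0k}{8}$$
*outside a set of measure at most $C/k$. Here $c_0=e^{-12}/3$ and $C$ is absolute.*

*Proof.* The error in Lemma 4 is $\eta=9C_02^{-k}$. For $\omega\in\{0,1\}^k$, put
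$$\tau(\omega)=\sum_{j=1}^k\omega_j4^{-j},\qquad I_\omega=\sum_{j=1}^k\omega_j2^{-j}+[0,2^{-k}).$$
Let $\mathcal T$ be the set of times $\tau(\omega)$. Choose smooth probability densities $\varphi_\omega\le2^{k+1}$ supported in $I_\omega$, and define
$$f=2^{-k}\sum_\omega f_\omega,\qquad f_\omega(y,z)=h_{\tau(\omega)}(y)\varphi_\omega(z).$$
The intervals $I_\omega$ are disjoint, so $f\le2R^m=M_k$.

Fix $\omega$ and let $t=\tau(\omega)$. For each $j$ with $\omega_j=1$, let $\mathcal B_j$ be the set of strings $\omega'$ that agree with $\omega$ before position $j$ and have $\omega'_j=0$. These sets are disjoint, and $|\mathcal B_j|=2^{k-j}$. For $\omega'\in\mathcal B_j$, the lag $D=t-\tau(\omega')$ satisfies
$$\tfrac23\,4^{-j}\le D\le\tfrac43\,4^{-j}.$$

Start the diffusion from $f_{\omega'}$. Let $E$ be the event that both of the following hold:

- $\gamma(Y_s)=0$ for all $s\le\tau(\omega')$;
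- $\gamma(Y_s)=1$ for at least half of the time interval $[\tau(\omega')+\delta,t]$.

At each time in that interval, $\Pr(\gamma(Y_s)\ne1)\le2\eta$ by Lemma 4. Markov's inequality and part (a) of the lemma give $\Pr(E^c)\le5\eta$.

Given the path of $Y$, the displacement $Z_t-Z_0$ is a centered Gaussian variable taken modulo one. Its variance is $A=\int_0^t\gamma(Y_s)^2ds$. On $E$,
$$\tfrac16\,4^{-j}\le\tfrac12(D-\delta)\le A\le D\le\tfrac43\,4^{-j}.$$
Every $z\in I_\omega$ lies within $2^{1-j}$ of $Z_0\in I_{\omega'}$. On $E$, the conditional density of $Z_t$ at such a point is therefore at least
$$(2\pi A)^{-1/2}\exp\Big(-\frac{4^{1-j}}{2A}\Big)\ge c_02^j.$$

Let $g_{\omega'}$ be the minimum of $1$ and the density of the measure $\Pr(E,\,Y_t\in\cdot)$. Part (b) of Lemma 4 and the bound on $\Pr(E^c)$ give
$$\int(1-g_{\omega'})\,d\lambda\le6\eta.$$
We have shown that $T_tf_{\omega'}(y,z)\ge c_02^jg_{\omega'}(y)$ almost everywhere on $\mathcal Y\times I_\omega$. Summing over $\omega'$ gives, on the same set,
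$$T_tf(y,z)\ge c_0\sum_{j:\,\omega_j=1}\bar g_j(y),\qquad \bar g_j=\frac1{|\mathcal B_j|}\sum_{\omega'\in\mathcal B_j}g_{\omega'}.$$

Each $\bar g_j$ takes values in $[0,1]$ and has mean at least $1-6\eta$. Write $|\omega|$ for the number of ones in $\omega$. By Markov's inequality, the last sum over $j$ is at least $|\omega|/2$ outside a set of $\lambda$-measure at most $12\eta$. By Chebyshev's inequality, $|\omega|\ge k/4$ for all but a fraction $4/k$ of the strings. The exceptional set thus has measure at most $12\eta+4/k\le C/k$. ∎

## 5. Realizing the Diffusion by a Random Walk

We now show that every admissible walk has (2) as a scaling limit along a suitable family of actions. We use the perturbed test function method of Papanicolaou, Stroock and Varadhan (1977). Its first step is the harmonic correction used by Kotani and Sunada (2000) for crystal lattices. Our freedom to choose the action lets us normalize the limiting covariance, whatever the walk.

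**Proposition 6.** *Suppose that a finite index subgroup $H\le G$ has a surjection $\pi:H\to W_{m+1}$. Let $\mu$ be admissible, and let $\gamma:\mathcal Y\to[0,1]$ be smooth. For $0<\varepsilon\le1$ there are actions of $G$ on $G/H\times\Xi$, preserving the uniform measure, whose averaging operators $P_\varepsilon$ satisfy*
$$\max_{n\le2/\varepsilon^2}\big\|P_\varepsilon^nf-T_{n\varepsilon^2}f\big\|_\infty=O(\varepsilon)\tag{3}$$
*for every smooth $f$ on $\Xi$. Functions on $\Xi$ are regarded as constant in the first coordinate.*

*Proof.* Implicit constants may depend on all the data, but not on $\varepsilon$.

**Step 1: the covariance of the walk.** Let $I=G/H$. Choose coset representatives $s(i)$ with $s(H)=1$, and put
$$\alpha(g,i)=\pi\big(s(gi)^{-1}g\,s(i)\big).$$
Then $\alpha(gg',i)=\alpha(g,g'i)\alpha(g',i)$. Write $w\mapsto\bar w\in\mathbb Z^{m+2}$ for the abelianization of $W_{m+1}$. Coordinate $0$ corresponds to $b$, and coordinate $r\ge1$ to $a_r$.

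The operator $Q\phi(i)=\sum_g\mu(g)\phi(gi)$ is symmetric and irreducible on the finite set $I$. Hence $1-Q$ is invertible on functions of mean zero.

The map $(g,i)\mapsto(g^{-1},gi)$ preserves the weight $\mu(g)$ and reverses the sign of $\bar\alpha(g,i)$. So $i\mapsto\sum_g\mu(g)\bar\alpha(g,i)$ has mean zero. We can therefore find $\chi:I\to\mathbb R^{m+2}$ such that
$$\zeta(g,i)=\bar\alpha(g,i)+\chi(gi)-\chi(i)$$
satisfies
$$\sum_g\mu(g)\zeta(g,i)=0\quad\text{for every }i.\tag{4}$$

Define
$$\Sigma=\frac1{|I|}\sum_{i,g}\mu(g)\,\zeta(g,i)\zeta(g,i)^{\mathsf T}.$$
This matrix is positive definite. Indeed, suppose $\theta^{\mathsf T}\Sigma\theta=0$. Then $\theta\cdot\zeta(g,i)=0$ for all $i$ and all $g$ in the support of $\mu$. The cocycle identity extends this to all $g\in G$. Taking $g\in H$ and $i=H$ gives $\theta\cdot\overline{\pi(g)}=0$. Since $\pi$ is onto, $\theta=0$.

**Step 2: the actions.** Let $\Sigma'=(\Sigma_{rs})_{r,s\ge1}$ and $\sigma=(\Sigma_{r0})_{r\ge1}$. The space $\{x\in\mathbb R^{m+1}:x\cdot\sigma=0\}$ has dimension at least $m$. Choose $m$ vectors in it that are orthonormal for $\Sigma'$, and use them as the rows of a matrix $V$. Then
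$$V\Sigma'V^{\mathsf T}=\mathrm{Id}_m,\qquad V\sigma=0.\tag{5}$$
Let $v_r$ be the columns of $V$, and let $\kappa=\Sigma_{00}^{-1/2}$. Define
$$a_r(y,z)=(y+\varepsilon v_r,\ z),\qquad b(y,z)=\big(y,\ z+\varepsilon\kappa\gamma(y)\big).$$

These maps preserve measure, and the $a_r$ commute. The conjugates of $b$ fix $y$ and translate $z$ by a function of $y$, so they commute too. We have thus defined an action of $W_{m+1}$ on $\Xi$. Let $G$ act on $I\times\Xi$ by
$$g(i,\xi)=\big(gi,\ \alpha(g,i)\xi\big).$$

Introduce the vector fields
$$X_0=\kappa\gamma(y)\partial_z,\qquad X_r=v_r\cdot\nabla_y\quad(r\ge1),\qquad X(\theta)=\sum_{r\ge0}\theta_rX_r.$$
By (5) and the choice of $\kappa$,
$$\tfrac12\sum_{r,s\ge0}\Sigma_{rs}X_rX_s=L.\tag{6}$$
Let $\mathcal S$ be the vector space of fields $\phi(y)\partial_z$ with $\phi$ smooth. Its members are skew-symmetric, and it contains all commutators $[X(\theta),X(\theta')]$.

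**Step 3: expansion of one step.** A fixed $w\in W_{m+1}$ acts by a map
$$(y,z)\mapsto\Big(y+\varepsilon Vp,\ \ z+\varepsilon\kappa\sum_qn_q\,\gamma(y+\varepsilon Vq)\Big).$$
Here $p$ and $q$ lie in $\mathbb Z^{m+1}$, the sum is finite, and $\bar w=(\sum_qn_q,\,p)$. For smooth $u$, Taylor's formula gives
$$u\circ w=u+\varepsilon X(\bar w)u+\varepsilon^2\big(\tfrac12X(\bar w)^2+S_w\big)u+O(\varepsilon^3\|u\|_{C^3}),\tag{7}$$
where $S_w\in\mathcal S$ does not depend on $\varepsilon$.

Consider the corrected function
$$Ju(i,\cdot)=u+\varepsilon X(\chi(i))u+\varepsilon^2\big(\tfrac12X(\chi(i))^2+U_i\big)u,$$
where the differential operators $U_i$, of order at most two, will be chosen below. Expand $P_\varepsilon Ju-Ju$ by (7). The term of order $\varepsilon$ is $\sum_g\mu(g)X(\zeta(g,i))u$, which vanishes by (4).

Abbreviate $\chi=\chi(i)$, $\chi'=\chi(gi)$ and $\alpha=\alpha(g,i)$. The operator multiplying $\varepsilon^2$ is
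$$\sum_g\mu(g)\Big[\tfrac12X(\bar\alpha)^2+X(\bar\alpha)X(\chi')+\tfrac12X(\chi')^2-\tfrac12X(\chi)^2+S_\alpha+U_{gi}-U_i\Big].$$
The first three terms add up to
$$\tfrac12X\big(\chi+\zeta(g,i)\big)^2+\tfrac12\big[X(\bar\alpha),X(\chi')\big].$$
By (4) again, the whole operator equals $L_i+((Q-1)U)_i$, where
$$L_i=\tfrac12\sum_g\mu(g)X(\zeta(g,i))^2+S_i,\qquad S_i\in\mathcal S.$$

By (6), the mean of $L_i$ over $i$ is $L+S$ for some $S\in\mathcal S$. Choose the $U_i$ to solve $((Q-1)U)_i=L+S-L_i$. This is possible because the right side has mean zero. We obtain
$$P_\varepsilon Ju-Ju=\varepsilon^2(L+S)u+O(\varepsilon^3\|u\|_{C^5}).\tag{8}$$

**Step 4: the drift vanishes.** For smooth $u$ and $v$, equation (8) gives
$$\big\langle(P_\varepsilon-1)Ju,\ Jv\big\rangle=\varepsilon^2\big\langle(L+S)u,\ v\big\rangle+O(\varepsilon^3).$$
The left side is symmetric in $u$ and $v$, because $P_\varepsilon$ is self-adjoint. So $L+S$ is symmetric, and hence so is $S$. But $S$ is also skew-symmetric, so $S=0$.

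**Step 5: iteration.** Let $u_t=T_tf$. Equation (8) and the identity $\partial_tu_t=Lu_t$ give
$$\big\|P_\varepsilon Ju_t-Ju_{t+\varepsilon^2}\big\|_\infty=O(\varepsilon^3)$$
uniformly for $t\le2$. The operator $P_\varepsilon$ is a contraction, so the total error over at most $2/\varepsilon^2$ steps is $O(\varepsilon)$. Since $\|Ju_t-u_t\|_\infty=O(\varepsilon)$, this proves (3). ∎

## 6. From Large Averages to Divergence

### 6.1 Proof of Theorem 3

Take $\gamma$, $f$ and $\mathcal T$ from Proposition 5, and apply Proposition 6. For $t\in\mathcal T$, let $n(t)=\lfloor t/(2\varepsilon^2)\rfloor$. Then $P_\varepsilon^{2n(t)}f\to T_tf$ uniformly as $\varepsilon\to0$. The set $\mathcal T$ is finite, so (1) holds with $c=c_0/16$ once $\varepsilon$ is small enough. ∎

### 6.2 Passing to Free Actions

**Lemma 7.** *If $G$ is amenable, Theorem 3 holds in any prescribed free action, with $C$ replaced by $C+2$ and with $\int f\,d\nu\le1$.*

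*Proof.* Let $\Omega_k$, $f_k$ and $n_0$ be given by Theorem 3. Apply the tower lemma to the prescribed action, with $\eta=1/k$ and
$$K=\bigcup_{n\le2n_0}\operatorname{supp}\mu^{*n}.$$
Discard any base of measure zero.

A free action of an infinite group has no atoms. So each base $B_i$, with its normalized measure, has a measure preserving map $\rho$ to $\Omega_k$. Extend $\rho$ by $\rho(gx)=g\rho(x)$ for $x\in B_i$ and $g\in F_i$. On every level $gB_i$, it sends the normalized measure to the measure of $\Omega_k$.

Let $f=f_k\circ\rho$ on the towers, and $f=0$ elsewhere. Then $0\le f\le M_k$ and $\int f\,d\nu\le1$. On each level $gB_i$ with $Kg\subset F_i$,
$$P^{2n}f=(P^{2n}f_k)\circ\rho\qquad(n\le n_0).$$
These levels have total measure at least $1-2/k$, and the claim follows from (1). ∎

### 6.3 Proof of Theorem 2

Put
$$\psi_k=\max\Big\{1,\ \sup_{1\le u\le M_k}\frac{\Phi(u)}u\Big\}.$$
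Since $\log\log M_k=O(k)$, the hypothesis on $\Phi$ gives $\psi_k/k\to0$. Choose $k_j$ with $\psi_{k_j}/k_j\le4^{-j}$, and set $\theta_j=2^j/k_j$. Then
$$k_j\ge4^j,\qquad \theta_j\le\theta_j\psi_{k_j}\le2^{-j}.$$

Apply Theorem 3 for each $k_j$. Regard the resulting functions $f_j$ as functions on the product of the resulting actions. If $G$ is amenable and a free action is prescribed, use Lemma 7 instead to place all the $f_j$ in that action. In either case, define
$$f=\sup_j\theta_jf_j.$$

We have $\int f\,d\nu\le\sum_j\theta_j<\infty$, and $\theta_jf_j\to0$ almost everywhere. So the supremum is attained almost everywhere on $\{f>1\}$. Since $\theta_jf_j\le M_{k_j}$, it follows that
$$\int\Phi(f)\,d\nu\le\Phi(1)+\sum_j\psi_{k_j}\theta_j<\infty.$$

Outside a set of measure at most $(C+2)4^{-j}$, positivity of $P$ gives
$$\sup_nP^{2n}f\ge\theta_j\,ck_j=c\,2^j.$$
By the Borel–Cantelli lemma, this supremum is infinite almost everywhere. Each $P^{2n}f$ is finite almost everywhere, so the upper limit is infinite as well.

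Finally, both integrability statements and the divergence hold in almost every ergodic component. Any such component gives the required ergodic action. ∎

## 7. Conclusions

Amenability does not imply the $L^1$ ergodic theorem for simple random walk. On the solvable groups of Lemma 1, every free action has an integrable function whose tempered Følner averages converge and whose random walk averages are unbounded almost everywhere. No choice of finite generating set avoids this.

The method has a definite limit. It needs clocks of unbounded dimension inside one group, and the clock must control a second motion. For metabelian groups it gives the bound $c'\log d$ on $\mathbb Z\wr\mathbb Z^d$, but it does not give divergence on any single such group. It says nothing about symmetric measures of infinite support on $\mathbb Z$.

## Appendix A. Proof of Lemma 4

The proof is a random coding argument of the kind known as soft covering (Wyner, 1975; Han and Verdú, 1993). Put
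$$N_0=R^m\big(2\pi e(2+\delta/2)\big)^{-m/2},\qquad N=\lceil N_0\rceil.$$
Since $R^2=100m$, we have $N_0\ge1$ and so $N\le2N_0$. We will choose centers $x_1,\dots,x_N\in\mathcal Y$ at the end of the proof.

Let $B$ be standard Brownian motion in $\mathbb R^m$ started at zero, and let $\iota$ be an independent uniform element of $\{1,\dots,N\}$. Define $h_\tau$ to be the density of $x_\iota+B_{2-\tau}$ on $\mathcal Y$. We may then realize the process as
$$Y_s=x_\iota+B_{2-\tau+s}.$$
A one-dimensional Gaussian density of variance at least one, periodized with period $R\ge10$, is at most $(2\pi)^{-1/2}+1/R<1$. Hence $h_\tau\le R^m$.

**The switch.** Let
$$r_1^2=m(2+\delta/8),\qquad r_2^2=m(2+\delta/4).$$
Choose a smooth $\gamma:\mathcal Y\to[0,1]$ that vanishes within distance $r_1$ of the set of centers and equals one at distance at least $r_2$ from it.

Let $p_v$ be the centered Gaussian density on $\mathbb R^m$ with covariance $v\,\mathrm{Id}_m$. It is at least $(2\pi ev)^{-m/2}$ on the ball of radius $\sqrt{mv}$. That ball therefore has volume at most $(2\pi ev)^{m/2}$. Consequently
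$$\lambda\{\gamma\ne1\}\le2\Big(\frac{2+\delta/4}{2+\delta/2}\Big)^{m/2}\le2e^{-m\delta/20}.$$

**Property (a).** The martingale $|B_s|^2-ms$ has variance $8m$ at time $2$. Doob's inequality gives
$$\Pr\Big(\sup_{s\le2}|B_s|>r_1\Big)\le\frac{8m}{(m\delta/8)^2}=\frac{512}{m\delta^2}.$$
Outside this event, $\gamma(Y_s)=0$ for all $s\le\tau$. The estimates so far hold for every choice of centers.

**Property (b).** Let $v=2+\delta$. The law of $Y_{\tau+\delta}$ is that of $x_\iota+B_v$, and does not depend on $\tau$. Let $\tilde p$ be the restriction of $p_v$ to the annulus
$$\big|\,|x|^2-mv\,\big|\le mv\delta/10.$$
This annulus lies in the open ball of radius $R/2$, so we may regard $\tilde p$ as a function on $\mathcal Y$. Chebyshev's inequality and the formula for $p_v$ give
$$1-\int\tilde p\,dx\le\frac{200}{m\delta^2},\qquad \sup\tilde p\le(2\pi ev)^{-m/2}e^{m\delta/20}.$$
The density of $Y_{\tau+\delta}$ is at least
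$$\Gamma(y)=\frac{R^m}N\sum_{l=1}^N\tilde p(y-x_l).$$

Now take the centers independent and uniform. For each $y$ we have $\mathbb E\,\Gamma(y)=\int\tilde p\,dx$, and
$$\operatorname{Var}\Gamma(y)\le\frac{R^m}N\sup\tilde p\le\Big(\frac{2+\delta/2}{2+\delta}\Big)^{m/2}e^{m\delta/20}\le e^{-m\delta/20}.$$
Some choice of centers therefore satisfies
$$\int|\Gamma-1|\,d\lambda\le\frac{200}{m\delta^2}+e^{-m\delta/40}.$$
Fix such a choice. The right side then bounds $\int(1-q_{\tau+\delta})_+\,d\lambda$. This integral is the total variation distance to the stationary law, so it cannot increase at later times.

Each of the error terms above is at most $C_0/(m\delta^2)$ for a suitable absolute constant $C_0$. ∎
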